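\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\head}[1]{\par\bigskip{\bf #1}\ }
\newcommand{\pf}{\par\medskip{\bf Proof}\ }
\newcommand{\QED}{{\bf QED}}

\begin{document}

\title{\bf On the $q$-commutation relations and the classification problem for II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study II$_1$ factors obtained by applying the Fock representation of the $q$-commutation relations to a bundle of Hilbert spaces. To every Borel action of the unitary group $U(\ell^2)$ on a standard Borel space $Z$ we associate a Borel family $(N_z)_{z\in Z}$ of such factors, with
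\[
N_z\cong N_{z'}\ \Longleftrightarrow\ z \mbox{ and } z' \mbox{ lie in the same orbit.}
\]
Thus isomorphism of II$_1$ factors is universal for actions of the unitary group. This determines its exact Borel complexity and proves a conjecture of Sasyk and T\"ornquist.
\end{abstract}

\section{Introduction and statement of results}

This paper concerns the isomorphism problem for von Neumann algebras built from the $q$-commutation relations of Greenberg \cite{G} and Bo\.zejko and Speicher \cite{BS1},
\begin{equation}\label{qccr}
\ell(h)^*\ell(k)-q\,\ell(k)\ell(h)^*=\langle h,k\rangle I,\qquad h,k\in H .
\end{equation}
Here $H$ is a separable real Hilbert space and the $\ell(h)$ are the creation operators on the twisted Fock space. The C*-algebra which they generate does not detect the deformation. For $2\le\dim H<\infty$ it is the Cuntz--Toeplitz algebra, as was shown by Dykema and Nica \cite{DN} for $|q|\le 0.44$ and by Kuzmin \cite{Ku} for $|q|<1$. The von Neumann algebra $\Gamma(H)$ generated by the operators $\ell(h)+\ell(h)^*$ behaves differently. When $\dim H=\infty$, Caspers \cite{C} distinguished the case $q\ne0$ from the case $q=0$, and Ding and Yang \cite{DY} proved that $\Gamma(H)$ determines $q$. From now on we fix $q$ with $0<|q|<1$, we take $\dim H=\infty$, and we denote the II$_1$ factor $\Gamma(H)$ by $M$. Every $V$ in the orthogonal group $O(H)$ induces an automorphism $\Gamma(V)$ of $M$.

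We shall let $H$ vary in a bundle. Let $X=\{0,1\}^{\mathbb N}$, regarded as a compact group with Haar measure $\mu$. Let $\Lambda\subset X$ be the subgroup of finitely supported sequences, and write $x\sim y$ when $x+y\in\Lambda$. A {\em cocycle} is a Borel map $\pi$ which assigns to each pair $x\sim y$ an operator $\pi(x,y)\in O(H)$, with $\pi(x,y)\pi(y,y')=\pi(x,y')$. It gives a trace preserving action of $\Lambda$ on $L^\infty(X,M)$ and a crossed product:
\begin{equation}\label{Npi}
(\alpha_\gamma f)(x)=\Gamma(\pi(x,x+\gamma))\big(f(x+\gamma)\big),\qquad
N(\pi)=L^\infty(X,M)\rtimes_\alpha\Lambda .
\end{equation}
The algebras $N(\pi)$ are II$_1$ factors. Our aim is to show that classifying them is exactly as hard as classifying all von Neumann algebras with separable predual.

Difficulty is measured here by Borel reducibility. If $E,F$ are equivalence relations on standard Borel spaces, then $E$ is {\em Borel reducible} to $F$ when there is a Borel map $f$ such that $z\,E\,z'\Leftrightarrow f(z)\,F\,f(z')$. The von Neumann algebras on $\ell^2$ form a standard Borel space (Effros \cite{E}). Woods \cite{W} showed that isomorphism of factors is not smooth. Sasyk and T\"ornquist \cite{ST1} showed that isomorphism of II$_1$ factors lies strictly above isomorphism of countable structures. They also gave an upper bound \cite{ST2}. Two von Neumann algebras on $\ell^2$ are isomorphic if and only if their infinite multiples are unitarily conjugate, so isomorphism is Borel reducible to the orbit relation of a Borel action of $U(\ell^2)$. (This group always carries the strong operator topology.)

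Call an equivalence relation {\em universal for actions of the unitary group} if it is Borel reducible to the orbit relation of some Borel action of $U(\ell^2)$, and if every such orbit relation is Borel reducible to it. It was conjectured in \cite{ST2} that isomorphism of II$_1$ factors has this property. For separable C*-algebras, the exact complexity of isomorphism was found by Sabok \cite{Sa}.

Our main result is the following.

\head{Theorem} Let $G$ be a closed subgroup of $U(\ell^2)$, acting in a Borel way on a standard Borel space $Z$. There are cocycles $\pi_z$, $z\in Z$, such that the II$_1$ factors $N_z=N(\pi_z)$ form a Borel family with the following two properties.

$1^o$ If $Gz=Gz'$, then $N_z\cong N_{z'}$.

$2^o$ If $N_z$ and $N_{z'}$ are stably isomorphic, then $Gz=Gz'$.

\noindent Consequently:

$3^o$ Isomorphism of II$_1$ factors with separable predual is universal for actions of the unitary group. In particular, it is Borel bireducible with isomorphism of arbitrary von Neumann algebras with separable predual.

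$4^o$ The same holds for factors of type II$_\infty$, for full factors of type II$_1$, and for full factors of type III$_\lambda$, for each fixed $0<\lambda\le1$.

\bigskip

It follows, for instance, that measure preserving transformations up to conjugacy, or closed subsets of $\ell^2$ up to rotation, admit II$_1$ factors as complete invariants. The factors $N_z$ have good approximation properties. Each is generated by an increasing sequence of subalgebras isomorphic to $M_{2^n}(\mathbb C)\otimes L^\infty(X,M)$. So it inherits from $M$ the Haagerup property and embeddability into $R^\omega$ (see \cite{BKS}, \cite{Sn}).

The idea of the proof is as follows. Because $q\neq0$, the factor $N(\pi)$ remembers $\pi$ up to a change of base and a coboundary. We choose a dense sequence in $G$, and let the flip of the $n$-th coordinate of $X$ act by an operator which records the $n$-th term of the sequence and its effect on $z$. Another dense sequence gives an equivalent cocycle, and this yields $1^o$. The weak limits of the operators attached to single flips survive equivalence, and this yields $2^o$.

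Several ingredients come from earlier work. The averaging formula of Lemma 2.3 goes back to \cite{BKS}, and appears with norm convergence in \cite{DY}. The idea of comparing the two orders of a product of $q$-Gaussian elements is also used in \cite{DY}, to recover $q$. Lemma 3.2 follows the pattern of Popa's spectral gap arguments \cite{P}. Central sequences are used to locate abelian subalgebras in, among other places, \cite{Sp}. Sections 5 and 6 are inspired by the uniqueness theorem for cocycles with dense range \cite{GS} and by Schmidt's essential values \cite{Sc}.

Section 2 collects what we need about the twisted Fock space. In Section 3 we describe the isomorphisms between $M$ and its corners, and in Section 4 we use this to recover $\pi$ from $N(\pi)$. Section 5 contains the construction of $\pi_z$ and the proof of $1^o$. The other assertions are proved in Section 6.

\section{Preliminaries}

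{\bf 2.1 The twisted Fock space} For a separable real Hilbert space $K$ we put $\T(K)=\bigoplus_{n\ge0}\T_n(K)$. Here $\T_0(K)=\mathbb C\Omega$, and $\T_n(K)$ is the $n$-th tensor power of the complexification of $K$, with the inner product
\begin{equation}\label{ip}
\langle k_1\odot\cdots\odot k_n,\ k_1'\odot\cdots\odot k_n'\rangle
=\sum_{\sigma\in S_n}q^{\operatorname{inv}(\sigma)}\prod_{i=1}^n\langle k_i,k'_{\sigma(i)}\rangle .
\end{equation}
We write $\odot$ for concatenation of tensors and keep $\otimes$ for Hilbert space tensor products. The vector $k_1\odot\cdots\odot k_n$ is a {\em word} of length $n$ with letters $k_i\in K$. On each $\T_n(K)$ the norm is equivalent to the usual one (\cite{BS1}; \cite{DN}, Lemma 4.1). Hence the words of length $n$ in an orthonormal basis of $K$ form a Riesz basis of $\T_n(K)$. By \cite{B},
\begin{equation}\label{boz}
\big\|\odot:\T_m(K)\otimes\T_n(K)\to\T_{m+n}(K)\big\|\le C:=\prod_{i\ge1}(1-|q|^i)^{-1/2}.
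\end{equation}
A contraction $T:K\to K'$ induces $\T(T)=\bigoplus_n T^{\otimes n}$, whose $n$-th summand has norm at most $\|T\|^n$.

Put $\ell(\xi)\eta=\xi\odot\eta$ and $r(\xi)\eta=\eta\odot\xi$, and let $Q$ be the operator equal to $q^n$ on $\T_n(K)$. For $h,k\in K$, the operator $\ell(h)^*$ sends a word to the sum over $i$ of the word with its $i$-th letter $k_i$ deleted, multiplied by $q^{i-1}\langle h,k_i\rangle$. The operator $r(h)^*$ does the same from the right. Besides (\ref{qccr}) we have
\begin{equation}\label{lr}
\ell(h)^*r(k)-r(k)\ell(h)^*=\langle h,k\rangle Q .
\end{equation}

\head{2.2 The algebras $\Gamma(K)$} We refer to \cite{BKS} for the facts in this subsection. The algebra $\Gamma(K)$ is generated by the operators $s(k)=\ell(k)+\ell(k)^*$, $k\in K$, and $\|s(k)\|\le2C\|k\|$. The vacuum state $\tau$ is a faithful trace, and we identify $L^2(\Gamma(K))$ with $\T(K)$. Right multiplication by $s(k)$ is then $r(k)+r(k)^*$, and the involution reverses words. The joint moments of $s(k_1),\ldots,s(k_n)$ are universal polynomials in the numbers $\langle k_i,k_j\rangle$. If $\dim K=\infty$, then $\Gamma(K)$ is a nonamenable II$_1$ factor.

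An isometry $V:K\to K'$ induces a trace preserving embedding $\Gamma(V)$, which acts on $L^2$ as $\T(V)$. If $H\subset K$, the trace preserving expectation $E:\Gamma(K)\to M$ is the projection onto $\T(H)$. Relation (\ref{lr}) gives
\begin{equation}\label{sxs}
E\big(s(k)\,x\,s(k')\big)=\langle k,k'\rangle\,Qx,\qquad x\in M,\quad k,k'\in K\ominus H .
\end{equation}

The Wick formula implies the following {\em product rule}. The product in $\Gamma(K)$ of two words $w,w'$ is a linear combination of words obtained from $w\odot w'$ by deleting some pairs of non-orthogonal letters, each pair having one letter in $w$ and one in $w'$. Multiplication by a fixed element of $\Gamma(K)$ is $L^2$-continuous, so the rule also applies to elements of $\Gamma(K)$ lying in closed spans of words.

\head{2.3 Lemma} Let $e_1,\ldots,e_d$ and $f_1,\ldots,f_d$ be two orthonormal families in $K$. The operator $\xi\mapsto\frac1d\sum_j s(e_j)\,\xi\, s(f_j)$ on $\T(K)$ differs from $\big(\frac1d\sum_j\langle e_j,f_j\rangle\big)Q$ by at most $\delta_d:=4C^2d^{-1/2}$ in norm.

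\pf By (\ref{lr}), the difference is
\[
\frac1d\sum_j\big(\ell(e_j)r(f_j)+\ell(e_j)r(f_j)^*+r(f_j)\ell(e_j)^*+\ell(e_j)^*r(f_j)^*\big).
\]
By (\ref{boz}), the rows $(\ell(e_j))_j$ and $(r(f_j))_j$ have norm at most $C$, and the corresponding columns have norm at most $C\sqrt d$. So each of the four sums has norm at most $C^2\sqrt d$. \QED

\head{2.4 Lemma} For a closed subspace $K_0\subset K$, let $\W(K,K_0)\subset\T(K)$ be the common kernel of the operators $\ell(h)^*$, $h\in K_0$. Concatenation defines a unitary
\[
\T(K_0)\otimes\W(K,K_0)\longrightarrow\T(K),
\]
under which the left action of $\Gamma(K_0)$ is its action on the first factor.

\pf Relation (\ref{qccr}) gives $\langle u\odot w,u'\odot w'\rangle=\langle u,u'\rangle\langle w,w'\rangle$ for words $u,u'$ in $K_0$ and $w,w'\in\W(K,K_0)$. The orthogonal complement of $\W(K,K_0)$ is the closed span of the words whose first letter is in $K_0$, so surjectivity follows by induction on the length. The unitary carries $\ell(h)\otimes I$ to $\ell(h)$ for $h\in K_0$. \QED

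\section{The isomorphisms $\theta:M\to pMp$}

{\bf 3.1 Proposition} Let $p\in M$ be a nonzero projection and $\theta:M\to pMp$ an isomorphism. Then $p=1$, and $\theta=\Ad(u)\circ\Gamma(V)$ for a unitary $u\in M$ and a uniquely determined $V\in O(H)$.

\bigskip

The proof occupies this section. We fix $\theta$ and an orthonormal basis $(e_j)$ of $H$, and put $s_j=s(e_j)$. Let $L,L_0,L_1,\ldots$ be copies of $H$, and let $K=H\oplus L_0\oplus L_1\oplus\cdots$. For $y\in\Gamma(H\oplus L)$ we denote by $y_i$ the copy of $y$ in $\Gamma(H\oplus L_i)\subset\Gamma(K)$. We say that $y$ has {\em degree} $D$ if it lies in the closed span of the words having $D$ letters in $L$ and all other letters in $H$.

\head{3.2 Lemma} There is a selfadjoint $y\in p\,\Gamma(H\oplus L)\,p$, of some degree $D\ge1$, such that the family
\[
\theta(s_1),\theta(s_2),\ldots,\ y_0,y_1,\ldots
\]
has, with respect to $\tau/\tau(p)$, the same joint moments as the operators $s(k)$ attached to an orthonormal family of vectors $k$.

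\pf Let $K'$ be either $H\oplus L$ or $K$. For an isometry $V:H\to K'$ put $\theta_V=\Gamma(V)\circ\theta$, and define selfadjoint operators on $\T(K')$ by
\[
\Phi_{V,d}\,\xi=\frac1d\sum_{j=1}^d\theta_V(s_j)\,\xi\,\theta_V(s_j).
\]
For fixed $d$, the map $V\mapsto\Phi_{V,d}$ is continuous for the strong topologies. If $V$ is onto, then $\theta_V$ is an isomorphism onto a corner of $\Gamma(K')$. In that case Lemma 2.3 shows that $\Phi_{V,d}$ is within $\delta_d$ of an operator $\Phi_V$ unitarily equivalent to $Q\oplus0$, whose eigenspace for the eigenvalue $q$ is $\theta_V(s(H)+is(H))$.

Every isometry $H\to K'$ is a strong limit of surjective ones, so $\|\Phi_{V,d}-\Phi_{V,d'}\|\le\delta_d+\delta_{d'}$ for all $V$. Hence $\Phi_V=\lim_d\Phi_{V,d}$ exists for all $V$, is within $\delta_d$ of $\Phi_{V,d}$, and is strongly continuous in $V$. By strong continuity of the functional calculus, the spectrum of $\Phi_V$ lies in $\{0\}\cup\{q^n:n\ge0\}$, and the spectral projection $P_V$ for the isolated point $q$ is strongly continuous in $V$. These operators commute with the involution. Lemma 2.3 also gives $\Phi_V\theta_V(s_j)=q\,\theta_V(s_j)$.

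Let $\iota:H\to K'$ be the inclusion, and let $\E(K')$ be the range of $P_\iota$. Choose surjective $V_m\to\iota$. A selfadjoint vector $\xi\in\E(K')$ is the $L^2$-limit of $P_{V_m}\xi=\theta_{V_m}(s(h_m))$, where $(h_m)$ is a bounded sequence in $H$. These approximants are bounded in operator norm. Hence $\xi\in p\,\Gamma(K')\,p$, and joint moments of such vectors pass to the limit. So every selfadjoint family in $\E(K')$ which is orthonormal for $\tau/\tau(p)$ has the joint moments described in the statement.

We claim that $\E(H\oplus L)\not\subset\T(H)$. For $x\in\Gamma(H\oplus L)$ and every $d$,
\[
\|(\Phi_V-\Phi_\iota)x\|_2\le\|x\|\Big(2\delta_d+4C\max_{j\le d}\|\theta_V(s_j)-\theta(s_j)\|_2\Big).
\]
We apply this to $x=\theta_V(s_n)$. Since $q$ is isolated in the spectrum of $\Phi_\iota$, we get
\begin{equation}\label{unif}
\sup_n\ \dist\big(\theta_V(s_n),\E(H\oplus L)\big)\to0\qquad\mbox{as }V\to\iota .
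\end{equation}
Now take $Vh=Th\oplus(I-T^2)^{1/2}h$, where $T\ge0$ has finite rank and $\|T\|<1$. Such isometries come arbitrarily close to $\iota$. The operator $\T(T)$ is compact, so $E(\theta_V(s_n))=\T(T)\theta(s_n)\to0$ as $n\to\infty$. On the other hand $\|\theta_V(s_n)\|_2^2=\tau(p)$. Together with (\ref{unif}), this proves the claim.

The projections onto the vectors of a given degree commute with the involution and with left and right multiplication by $M$. So they preserve $\E(H\oplus L)$, and this space contains a selfadjoint $y$ of some degree $D\ge1$ with $\tau(y^2)=\tau(p)$. The elements $\theta(s_j)$ and $y_i$ then form an orthonormal family in $\E(K)$. \QED

\bigskip

We fix such a $y$. The family in Lemma 3.2 generates a copy of $\Gamma(H\oplus\ell^2_{\mathbb R})$ in which $\Gamma(H)$ corresponds to $pMp$. Computing in this copy, we find
\begin{equation}\label{yxy}
E\big(y\,\theta(x)\,y\big)=\theta(Qx)\quad(x\in M),\qquad
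E(y_1\cdots y_n\,y_n\cdots y_1)=p,
\end{equation}
\begin{equation}\label{cross}
\|y_0y_1\|_2^2=\|y_1y_0\|_2^2=\tau(p),\qquad\langle y_1y_0,y_0y_1\rangle=q\,\tau(p).
\end{equation}

\head{3.3 Lemma} We have $D=1$. Moreover, $y_0y_1\cdots y_n$ lies in the closed span of the words $u\odot k_0\odot k_1\odot\cdots\odot k_n\odot v$, where $k_i\in L_i$ and $u,v$ are words in $H$.

\pf Consider the words having $D$ letters in $L_0$, $D$ letters in $L_1$, and all other letters in $H$. Let $F_{01}$ be the closed span of those in which all the $L_0$-letters precede all the $L_1$-letters, and define $F_{10}$ symmetrically. By the product rule, $y_0y_1\in F_{01}$ and $y_1y_0\in F_{10}$.

Define a form $\langle\cdot,\cdot\rangle'$ as in (\ref{ip}), except that an inversion between an $L_0$-letter and an $L_1$-letter has weight $1$ instead of $q$. By \cite{BS2}, any symmetric choice of weights in $[-1,1]$ gives a positive semidefinite form. The two forms agree on pairs of words from $F_{01}$, and on pairs of words from $F_{10}$. For one word of each kind, $\langle\xi,\eta\rangle=q^{D^2}\langle\xi,\eta\rangle'$. So, by the Cauchy--Schwarz inequality, the orthogonal projection $P$ onto $F_{01}$ has norm at most $|q|^{D^2}$ on $F_{10}$. Comparing with (\ref{cross}), we get $D=1$ and $P(y_1y_0)=q\,y_0y_1$. If $\Sigma$ denotes the unitary induced by exchanging $L_0$ and $L_1$, this says that
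\begin{equation}\label{eig}
P\Sigma(y_0y_1)=q\,y_0y_1 .
\end{equation}

Call the number of letters between the $L_0$-letter and the $L_1$-letter of a word its {\em gap}. The projection $P$ preserves length. It commutes with $\ell(h)$ and $r(h)$ for $h\in H$, because $F_{01}$ is invariant under these operators and their adjoints. Therefore $P$ maps a word of gap $m$ into the closed span of the words of gap at most $m$.

To find the leading term, take $k_0\in L_0$, $k_1\in L_1$ and $h_1,\ldots,h_m\in H$. Put $h_{m+1}=k_0$, and define
\[
w_0=k_1,\qquad w_i=w_{i-1}\odot h_i-q^i\,h_i\odot w_{i-1}\quad(1\le i\le m+1).
\]
By (\ref{qccr}), (\ref{lr}) and induction, every $w_i$ lies in $\W(K,H\oplus L_0)$. The words spanning $F_{01}$ begin with a letter in $H\oplus L_0$, so $Pw_{m+1}=0$. Only two terms in the expansion of $w_{m+1}$ have gap $m$. Hence, modulo words of smaller gap,
\[
P(k_1\odot h_1\odot\cdots\odot h_m\odot k_0)\equiv(-1)^mq^{(m+1)(m+2)/2}\ k_0\odot h_m\odot\cdots\odot h_1\odot k_1 .
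\]
The same formula holds with words in $H$ attached on both sides. Thus, in each fixed length, $P\Sigma$ preserves the finite filtration of $F_{01}$ by the gap, and its square acts on the $m$-th quotient as the scalar $q^{(m+1)(m+2)}$. This scalar equals $q^2$ only for $m=0$. By (\ref{eig}), $y_0y_1$ therefore involves only words of gap $0$.

The same is true of each $y_iy_{i+1}$. Expand $y_0\cdots y_n$, in each length, in the Riesz basis of words coming from orthonormal bases of $H,L_0,L_1,\ldots$. By the product rule, every word that occurs has exactly one letter from each of $L_0,\ldots,L_n$, and for each $i<n$ its $L_i$-letter immediately precedes its $L_{i+1}$-letter. \QED

\head{3.4 Lemma} We have $p=1$, and $y=u\,s(k)\,u^*$ for a unitary $u\in M$ and a unit vector $k\in L$.

\pf We identify $L$ with $L_0$. Put $\varepsilon_n=C^2|q|^n/(1-|q|^n)$, and consider only those $n$ for which $\varepsilon_n\le1/4$. Most objects below depend on $n$, and all limits are taken as $n\to\infty$.

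{\em Step 1.} Put $L'=L_1\oplus\cdots\oplus L_n$ and $\W=\W(H\oplus L',H)$, and let $(w_j)$ be an orthonormal basis of $\W$. By Lemma 2.4 we can write $y_1\cdots y_n=\sum_ja_j\otimes w_j$ with $a_j\in\T(H)$. For $x\in M$, (\ref{yxy}) gives $\sum_j\|xa_j\|_2^2=\tau(x^*xp)$. Hence $a_j\in M$ and $\sum_ja_ja_j^*=p$. Since $\W\subset\W(K,H\oplus L_0)$, Lemma 2.4 also identifies $\T(H\oplus L_0)\otimes\W$ with a subspace of $\T(K)$, and
\[
y_0y_1\cdots y_n=\sum_j ya_j\otimes w_j .
\]
Let $\X$ be the closed span of $\T(H)\odot L_0$; it is a left $M$-module. We shall show that
\begin{equation}\label{close}
\sum_j\dist(ya_j,\X)^2\le4\varepsilon_n^2 .
\end{equation}

Let $\Sc$ be the closed span of $\T_n(L')\odot\T(H)$. By Lemma 2.4 it is a copy of $\T_n(L')\otimes\T(H)$. For $h\in H$, the operator $\ell(h)^*$ acts on it as $q^nI\otimes\ell(h)^*$. Let $v$ run through an orthonormal basis of $\T(H)$ whose members have definite lengths $|v|$. Each $\eta\in\Sc$ equals $\sum_vv\odot\eta_v$, where $\eta_v=P_\W\ell(v)^*\eta$. By (\ref{boz}),
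\[
\sum_{|v|=m}\|\eta_v\|^2\le C^2|q|^{2mn}\|\eta\|^2 .
\]
The concatenation map $J:\T(H\oplus L_0)\otimes\Sc\to\T(H\oplus L_0)\otimes\W$ is the sum of the maps
\[
J_m(\xi\otimes\eta)=\sum_{|v|=m}(\xi\odot v)\otimes\eta_v,\qquad m\ge0 .
\]
A second use of (\ref{boz}) gives $\|J_m\|\le C^2|q|^{mn}$, so $\|J-J_0\|\le\varepsilon_n$. Also $J_0=I\otimes P_\W$, and $I-P_\W$ has norm at most $\varepsilon_n$ on $\Sc$. Hence $J$ is bounded below by $1-2\varepsilon_n\ge1/2$. For $\zeta\in\X\otimes\Sc$ we have $J_0\zeta\in\X\otimes\W$, and therefore $\dist(J\zeta,\X\otimes\W)\le2\varepsilon_n\|J\zeta\|$. By Lemma 3.3, $y_0\cdots y_n$ is of the form $J\zeta$. Its norm is at most $1$, and (\ref{close}) follows.

{\em Step 2.} We work in $\Gamma(H\oplus L)\ot B(\ell^2)$, with the trace $\tau\otimes\operatorname{Tr}$. Its $L^2$-space is $\T(H\oplus L)\otimes{\rm HS}$, where HS denotes the Hilbert--Schmidt operators. Put
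\[
a=\sum_ja_j\otimes e_{1j},\qquad\hat p=a^*a,\qquad\hat y=a^*(y\otimes1)a .
\]
Then $aa^*=p\otimes e_{11}$, so $\hat p$ is a projection of trace $\tau(p)$. By (\ref{yxy}), $(E\otimes{\rm id})(\hat y^2)=\hat p$.

By (\ref{close}) there is $\xi\in\X\otimes{\rm HS}$ with $\|\hat y-\xi\|_2\le2\varepsilon_n$. Let $\xi'$ be the part of $\xi$ of length at least $2$. Since $\hat y$ is selfadjoint, $\|\xi'-\xi'^*\|_2\le4\varepsilon_n$. The maps $v\otimes k\mapsto v\odot k$ and $v\otimes k\mapsto k\odot v$ are isometric on $\T(H)\otimes\T_1(L)$, with ranges $\X$ and $\X^*$, and (\ref{lr}) gives
\[
\langle v\odot k,\ k'\odot v'\rangle=\langle Qv,v'\rangle\langle k,k'\rangle .
\]
Thus $|\langle\xi',\xi'^*\rangle|\le|q|\,\|\xi'\|_2^2$, and so $(1-|q|)\|\xi'\|_2^2\le8\varepsilon_n^2$. It follows that the part $\hat s$ of $\hat y$ of length $1$ satisfies
\begin{equation}\label{lin}
\|\hat y-\hat s\|_2\to0 .
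\end{equation}

We have $\hat s=\sum_is(k_i)\otimes c_i$, with $(k_i)$ an orthonormal basis of $L$ and $c_i\in{\rm HS}$. Hence $(E\otimes{\rm id})(\hat s^*\hat s)=1\otimes c^2$, where $c=(\sum_ic_i^*c_i)^{1/2}\in{\rm HS}$. From (\ref{lin}) we get $\|\hat p-1\otimes c^2\|_1\to0$, and the Powers--St\o rmer inequality gives $\|\hat p-1\otimes c\|_2\to0$. Let $f$ be the spectral projection of $c$ for $(1/2,\infty)$. Among all projections, $1\otimes f$ minimizes the $L^2$-distance to $1\otimes c$. Therefore
\[
|\tau(p)-\operatorname{rank}f|\ \le\ \|\hat p-1\otimes f\|_2^2\ \to\ 0 .
\]
So $\tau(p)$ is an integer. This means that $p=1$, and that $f$ has rank one for large $n$.

{\em Step 3.} After multiplying $a$ on the right by a unitary of $1\otimes B(\ell^2)$, we may assume that $f=e_{11}$. Then $\|a_1^*a_1-1\|_2\to0$, so there are unitaries $u_n\in M$ with $\|a_1-u_n\|_2\to0$. The $(1,1)$ entry of (\ref{lin}) now provides unit vectors $k^{(n)}\in L$ such that $u_ns(k^{(n)})u_n^*\to y$ in $L^2$. Writing $v=u_m^*u_n$ and using (\ref{sxs}), we have
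\[
\big|\big\langle u_ns(k^{(n)})u_n^*,\ u_ms(k^{(m)})u_m^*\big\rangle\big|\le|\langle Qv,v\rangle|\le|q|+(1-|q|)\,|\tau(v)|^2 .
\]
The left side tends to $1$ as $m,n\to\infty$, hence so does $|\tau(u_m^*u_n)|$. Thus $(u_n)$ is a Cauchy sequence modulo scalars. After adjusting phases it converges in $L^2$ to a unitary $u$. Then $u^*yu=\lim_n s(k^{(n)})$ has the required form. \QED

\head{3.5 Proof of Proposition 3.1} We already know that $p=1$. By (\ref{yxy}), Lemma 3.4 and (\ref{sxs}),
\[
\theta(Qx)=u\,Q(u^*\theta(x)u)\,u^*,\qquad x\in M .
\]
So $\Ad(u^*)\circ\theta$ commutes with $Q$. It therefore maps $s(H)$, the selfadjoint part of the $q$-eigenspace, isometrically onto itself. Hence it equals $\Gamma(V)$ for some $V\in O(H)$.

For uniqueness, suppose that $\Gamma(V)=\Ad(v)$. Then $\frac1d\sum_{j\le d}s(Ve_j)\,v\,s_j=v\cdot\frac1d\sum_{j\le d}s_j^2$. The right side tends to $v$ in $L^2$, by Lemma 2.3 applied to $\Omega$. The same lemma, applied to the left side, gives $\|v\|_2\le\|Qv\|_2$. So $v$ is a scalar and $V=I$. \QED

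\section{Recovering $\pi$ from $N(\pi)$}

We write $A=L^\infty(X)$ and $B=L^\infty(X,M)$, and we denote the canonical unitaries of (\ref{Npi}) by $u_\gamma$. We regard $M$ as the algebra of constant functions in $B$. Since $\Lambda$ acts freely and ergodically on $X$, we have $A'\cap N(\pi)=B$, and $N(\pi)$ is a II$_1$ factor.

\head{4.1 Definition and Lemma} A cocycle $\pi$ is {\em admissible} if there is an orthonormal sequence $(e_j)$ in $H$ such that
\[
|\langle\pi(x,y)e_j,e_j\rangle|\le1/2\qquad\mbox{for all $j$ and all }x\sim y,\ x\ne y .
\]
Suppose that this holds. If $(v_n)$ is a bounded sequence in $N(\pi)$ with $\|[v_n,m]\|_2\to0$ for all $m\in M$, then $\|v_n-E_A(v_n)\|_2\to0$.

\pf Put $\Phi_d\,\xi=\frac1d\sum_{j\le d}s(e_j)\,\xi\,s(e_j)$ for $\xi\in L^2(N(\pi))=\bigoplus_\gamma L^2(B)u_\gamma$. On the fibre over $x$ of the summand $L^2(B)u_\gamma$, this is the operator of Lemma 2.3 with $f_j=\pi(x,x+\gamma)e_j$. Hence, on the orthogonal complement of $L^2(A)$, its norm is at most $\max(|q|,1/2)+\delta_d$.

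Since $A$ commutes with $M$, we may assume that $E_A(v_n)=0$ and $\|v_n\|\le1$. We have $\|\frac1d\sum_{j\le d}s(e_j)^2-1\|_2\le\delta_d$, so $\limsup_n\|\Phi_dv_n-v_n\|_2\le\delta_d$. Therefore
\[
\big(1-\max(|q|,1/2)\big)\limsup_n\|v_n\|_2\le2\delta_d
\]
for every $d$. \QED

\head{4.2 Lemma} Let $\pi,\pi'$ be admissible, and put $N=N(\pi)$, $N'=N(\pi')$. Suppose that $N$ is isomorphic to a corner of $N'$. Then there are nonzero projections $f,f'\in B$ and an isomorphism $fNf\to f'N'f'$ which maps $Af$ onto $Af'$.

\pf Let $\theta:N\to eN'e$ be an isomorphism. Since $A$ is diffuse, we may take $e\in A$. Through $\theta$, the space $eL^2(N')$ is an irreducible $N$-$N'$ bimodule. The left and right actions of $A$ give a projection valued measure $P$ on $X\times X$. The two actions of $B$ commute with $P$, while the unitaries $u_\gamma$, acting on either side, translate it. By irreducibility, $P$ takes only the values $0$ and $I$ on $\Lambda\times\Lambda$-invariant Borel sets.

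Let $\nu=\langle P(\cdot)e,e\rangle$, so that $\int a(x)a'(y)\,d\nu(x,y)=\tau(\theta(a)a')$ for $a,a'\in A$. Let $\nu^y$ be the conditional distribution of $x$ given $y$. Then $E_A(\theta(a))(y)=\int a\,d\nu^y$ on the support of $e$.

Suppose that almost every $\nu^y$ is nonatomic. For $m>n$, partition $X$ according to the coordinates $n+1,\ldots,m$, and let $a$ take independent random values $\pm1$ on the cells $O$ of this partition. The expected value of $\|E_A(\theta(a))\|_2^2$ is $\int\sum_O\nu^y(O)^2\,d\nu$. This tends to $0$ as $m\to\infty$, because the cells shrink to finite sets. So there are unitaries $a_n\in A$, depending only on the coordinates beyond $n$, with $\|E_A(\theta(a_n))\|_2\to0$. But $(a_n)$ is a central sequence in $N$, and $e$ commutes with $M$. Hence $\theta(a_n)$ asymptotically commutes with $M\subset N'$. Since $\|\theta(a_n)\|_2^2=\tau(e)$, this contradicts Lemma 4.1.

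Thus the Borel set $\{(x,y):\nu^y(\{x\})>0\}$ is not $P$-null. Its saturation under $\Lambda\times\Lambda$ carries $P$, and contains only countably many points with a given $y$. The same argument, applied to the central sequences $\theta^{-1}(a_ne)$ of $N$, shows that $P$ is carried by a Borel set with only countably many points for each $x$. By the Lusin--Novikov theorem (\cite{K1}, 18.10), the intersection of these two sets is a countable union of graphs of Borel injections $\Delta:Y\to X$, where $Y\subset X$.

Choose one of these graphs which is not $P$-null, and a nonzero vector $\xi$ in its spectral subspace. For every bounded Borel function $a$ we have $\xi a=\theta(a\circ\Delta)\xi$, where $a\circ\Delta$ is taken to be $0$ outside $Y$. The partial isometry $v\in eN'$ in the polar decomposition of $\xi$ satisfies the same relation. So $vv^*$ commutes with $\theta(A)$, $v^*v$ commutes with $A$, and $v^*\theta(A)v=Av^*v$. We take $f=\theta^{-1}(vv^*)$, $f'=v^*v$, and the isomorphism $\Ad(v^*)\circ\theta$. \QED

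\head{4.3 Proposition} Under the hypotheses of Lemma 4.2, there are a Borel set $Y\subset X$ of positive measure, a Borel injection $\Delta:Y\to X$ and a Borel map $b:Y\to O(H)$ with the following property. For all $x,y\in Y$ with $x\sim y$ we have $\Delta x\sim\Delta y$ and
\begin{equation}\label{coh}
\pi'(\Delta x,\Delta y)=b(x)\,\pi(x,y)\,b(y)^{-1}.
\end{equation}

\pf Taking relative commutants, we see that the isomorphism of Lemma 4.2 maps $fBf$ onto $f'Bf'$. We may cut it down by a projection of $fBf$, and conjugate on either side by partial isometries of $B$. So we may assume that $f=1_Y\otimes e_{11}$, where $(e_{ij})$ is a unital system of $m\times m$ matrix units in $M$. By uniqueness of the central decomposition, almost every nonzero fibre $f'(y)Mf'(y)$ is isomorphic to $e_{11}Me_{11}$. Proposition 3.1 shows that $M$ has trivial fundamental group, so $\tau(f'(y))=1/m$ for these $y$. We may therefore also assume that $f'=1_{Y'}\otimes e_{11}$. Tensoring with $M_m(\mathbb C)$ gives an isomorphism
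\[
\theta:1_YN1_Y\to1_{Y'}N'1_{Y'},\qquad\theta(B1_Y)=B1_{Y'} .
\]

After discarding null sets, $\theta$ is given on $B1_Y$ by $\theta(F)(\Delta x)=\beta_x(F(x))$. Here $\Delta:Y\to Y'$ is a measure class preserving Borel bijection and $x\mapsto\beta_x\in\Aut(M)$ is Borel. Proposition 3.1 defines a homomorphism $\Aut(M)\to O(H)$, $\Ad(u)\circ\Gamma(V)\mapsto V$, which is trivial on inner automorphisms. Its graph is a continuous image of $U(M)\times O(H)$. So the graph is analytic and the homomorphism is Borel (\cite{K1}, 14.12). Let $b(x)$ be the image of $\beta_x$.

Fix $\gamma\in\Lambda$ and expand $w=\theta(1_Yu_\gamma1_Y)=\sum_{\gamma'}w_{\gamma'}u_{\gamma'}$. For $F\in B1_Y$ we have $w\,\theta(F)=\theta(1_Y\alpha_\gamma F)\,w$. Hence, for almost every $x\in Y\cap(Y+\gamma)$ and every $\gamma'$,
\begin{multline*}
w_{\gamma'}(\Delta x)\ \Gamma(\pi'(\Delta x,\Delta x+\gamma'))\big(\theta(F)(\Delta x+\gamma')\big)\\
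=\beta_x\Gamma(\pi(x,x+\gamma))\big(F(x+\gamma)\big)\ w_{\gamma'}(\Delta x).
\end{multline*}
The projection $ww^*$ is the indicator of $\Delta(Y\cap(Y+\gamma))$. So for almost every such $x$ there is $\gamma'$ with $w_{\gamma'}(\Delta x)\ne0$. Letting $F$ run through $1_Y$ and a countable separating family of scalar functions, we get $\Delta x+\gamma'=\Delta(x+\gamma)$. Letting $F$ run through a countable generating family of constants, we see that $w_{\gamma'}(\Delta x)$ intertwines the automorphisms
\[
\Gamma\big(\pi'(\Delta x,\Delta(x+\gamma))\big)\circ\beta_{x+\gamma}\qquad\mbox{and}\qquad\beta_x\circ\Gamma(\pi(x,x+\gamma)).
\]
Since $M$ is a factor, these differ by an inner automorphism. This gives (\ref{coh}) for $y=x+\gamma$ and almost every $x$. Finally we remove from $Y$ the countably many exceptional null sets. \QED

\section{$Gz=Gz'$ implies $N_z\cong N_{z'}$}

{\bf 5.1 The cocycles $\pi_z$} Let $G$ and $Z$ be as in the Theorem. By \cite{BK}, Theorem 5.2.1, there is a Polish topology on $Z$, with the same Borel sets, for which the action is continuous. Let $\Aut[0,1]$ be the Polish group of invertible transformations preserving Lebesgue measure, with the topology of convergence in measure. The Gaussian construction embeds $U(\ell^2)$ in it as a closed subgroup (\cite{K2}, Appendix E). So we may assume that $G$ is a closed subgroup of $\Aut[0,1]$.

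Choose pairwise disjoint closed intervals $I_1,I_2,\ldots\subset[2,3]$, and continuous functions $\kappa_j:Z\to I_j$ which separate the points of $Z$. Let $S$ be the disjoint union of $[0,1]$ and $\mathbb N$, with Lebesgue measure on the first part and mass $2^{-j}$ at $j\in\mathbb N$. The group $G$ acts on $S$, trivially on $\mathbb N$. For $g\in G$ and $z\in Z$ define $\phi_{g,z}:S\to[0,3]$ by
\[
\phi_{g,z}(t)=g(t)\quad(t\in[0,1]),\qquad\phi_{g,z}(j)=\kappa_j(gz)\quad(j\in\mathbb N).
\]
The map $(g,z)\mapsto\phi_{g,z}\in L^1(S)$ is continuous, and
\begin{equation}\label{equi}
\phi_{g,hz}\circ h=\phi_{gh,z},\qquad h\in G .
\end{equation}

Let $H_1$ be $L^2(S,\mathbb C)$, regarded as a real Hilbert space. Give $\{-1,1\}^{\mathbb N}$ the product measure for which every coordinate function $\epsilon_n$ has mean $1/2$, and put $H_2=L^2(\{-1,1\}^{\mathbb N},\ell^2_{\mathbb R})$. Bounded functions act on these spaces by multiplication. We identify $H$ with $H_1\oplus H_2$. Fix a sequence $(g_n)$ in $G$, every tail of which is dense, and define
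\begin{equation}\label{piz}
\pi_z(x,y)=\exp\Big(i\sum_n(x_n-y_n)\,\phi_{g_n,z}\Big)\ \oplus\prod_{n:\,x_n\ne y_n}\epsilon_n,\qquad x\sim y .
\end{equation}
Here $x_n-y_n\in\{-1,0,1\}$ is computed in $\mathbb Z$. This is a cocycle. It is admissible, as one sees by taking for $(e_j)$ an orthonormal sequence of constant functions in $H_2$. We put $N_z=N(\pi_z)$.

All the $N_z$ act on $L^2(X)\otimes\T(H)\otimes\ell^2(\Lambda)$, with a common trace vector. They are generated by a fixed copy of $B$ and by countably many unitaries which are strongly continuous in $z$. Hence $z\mapsto N_z$ is Borel for the Effros structure.

\head{5.2 Proposition} $N_{hz}\cong N_z$ for all $h\in G$ and $z\in Z$.

\pf Every tail of either of the sequences $(\phi_{g_nh,z})_n$ and $(\phi_{g_n,z})_n$ is dense in the subset $\{\phi_{g,z}:g\in G\}$ of $L^1(S)$. We match the two sequences by going back and forth. At step $k$ we take the first unmatched index on one side, alternating sides, and match it with an unmatched index on the other side whose term is within $2^{-k}$. This produces a permutation $\sigma$ of $\mathbb N$ such that
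\[
\sum_n\|\phi_{g_{\sigma(n)},z}-\phi_{g_nh,z}\|_1<\infty .
\]
Therefore $\psi_x=\sum_nx_n(\phi_{g_{\sigma(n)},z}-\phi_{g_nh,z})$ defines a continuous map from $X$ to $L^1(S)$.

Define an automorphism $\Delta$ of the group $X$ by $(\Delta x)_{\sigma(n)}=x_n$. Let $W_h\xi=\xi\circ h$ for $\xi\in H_1$. Let $W_\sigma\in O(H_2)$ be the permutation of coordinates for which $W_\sigma\epsilon_nW_\sigma^{-1}=\epsilon_{\sigma(n)}$. Put $b(x)=e^{i\psi_x}W_h\oplus W_\sigma$. By (\ref{equi}) and (\ref{piz}),
\[
b(x)\,\pi_{hz}(x,y)\,b(y)^{-1}=\pi_z(\Delta x,\Delta y),\qquad x\sim y .
\]
So the formulas $\theta(F)(\Delta x)=\Gamma(b(x))(F(x))$ for $F\in B$, and $\theta(u_\gamma)=u_{\Delta\gamma}$, define an isomorphism of $N_{hz}$ onto $N_z$. \QED

\section{$N_z\cong eN_{z'}e$ implies $Gz=Gz'$}

{\bf 6.1 Proposition} If $N_z$ and $N_{z'}$ are stably isomorphic, then $Gz=Gz'$.

\pf By symmetry we may assume that $N_z$ is isomorphic to a corner of $N_{z'}$. Let $Y,\Delta,b$ be given by Proposition 4.3 for $\pi=\pi_z$ and $\pi'=\pi_{z'}$.

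Let $\gamma_n\in\Lambda$ be the sequence with a single $1$, in position $n$. Then $\gamma_n\to0$ in $X$. So for every Borel map $F$ from $X$ to a Polish space, $F(\cdot+\gamma_n)\to F$ in measure. We apply this to $1_Y$, $\Delta$ and $b$, the last two extended by constants, along a sequence $n_k\to\infty$ with $g_{n_k}\to1$. After passing to a subsequence, we find a point $x\in Y$ such that the points $x^k=x+\gamma_{n_k}$ satisfy
\[
x^k\in Y,\qquad\Delta x^k\to\Delta x,\qquad b(x^k)\to b(x).
\]
We may also assume that the sign $x^k_{n_k}-x_{n_k}$ is constant. Since $\epsilon_n\to1/2$ weakly, $\pi_z(x^k,x)$ converges weakly to
\[
T=e^{\pm i\phi_{1,z}}\oplus\tfrac12 I .
\]
Convergence in $O(H)$ implies strong convergence of the adjoints. So (\ref{coh}) gives
\begin{equation}\label{lim}
\pi_{z'}(\Delta x^k,\Delta x)\to T':=b(x)\,T\,b(x)^{-1}\qquad\mbox{weakly.}
\end{equation}
In particular, the spectrum of $|T'|$ is $\{1/2,1\}$.

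We first look at (\ref{lim}) on $H_2$. Let $F_k$ be the set of coordinates in which $\Delta x^k$ and $\Delta x$ differ. It is finite and nonempty, and $\min F_k\to\infty$. By independence, $\prod_{n\in F_k}\epsilon_n-2^{-|F_k|}\to0$ weakly. So $T'$ acts on $H_2$ as the scalar $\lim_k2^{-|F_k|}\le1/2$. This scalar must equal $1/2$, and thus $F_k$ is a single point $m_k$ for large $k$. Put $h_k=g_{m_k}$.

Next we look at (\ref{lim}) on $H_1$. Along a further subsequence, $\pi_{z'}(\Delta x^k,\Delta x)$ acts there as $\exp(\pm i\phi_{h_k,z'})$ with a constant sign. So $T'$ acts as multiplication by the weak* limit $c$ of these functions, and $|c|$ takes values in $\{1/2,1\}$. At the atoms $j\in\mathbb N$ we have $|c|=1$. On $[0,1]$ we have $\operatorname{Re}c\ge\cos1>1/2$. Hence $|c|=1$ almost everywhere, and the convergence to $c$ takes place in $L^2(S)$. Since $3<\pi$, the functions $\phi_{h_k,z'}$ converge in measure to some $\psi:S\to[0,3]$, and $c=e^{\pm i\psi}$.

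Now $H_1$ is the eigenspace of both $|T|$ and $|T'|$ for the eigenvalue $1$, so $b(x)H_1=H_1$. On $H_1$, the symmetric parts of $T$ and $T'$ are $\cos\phi_{1,z}$ and $\cos\psi$. Applying $\arccos$, we obtain
\begin{equation}\label{conj}
b(x)\,\phi_{1,z}\,b(x)^{-1}=\psi\qquad\mbox{as operators on }H_1 .
\end{equation}

Let $h$ be the restriction of $\psi$ to $[0,1]$. As the limit in measure of the $h_k$, it is a measure preserving map of $[0,1]$ into itself. Restrict (\ref{conj}) to the spectral subspace for $[0,1]$, and complexify. We find that two copies of multiplication by $h$ on $L^2[0,1]$ are unitarily equivalent to two copies of multiplication by $t$. So multiplication by $h$ has multiplicity one. Hence $h$ generates $L^\infty[0,1]$, which means that $h\in\Aut[0,1]$. Since $h_k\to h$ and $G$ is closed, $h\in G$.

By continuity of the action, $\psi(j)=\kappa_j(hz')$ for $j\in\mathbb N$. This is the only eigenvalue of $\psi$ in $I_j$, and $\kappa_j(z)$ is the only eigenvalue of $\phi_{1,z}$ in $I_j$. So (\ref{conj}) gives $\kappa_j(z)=\kappa_j(hz')$ for every $j$. That is, $z=hz'$. \QED

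\head{6.2 End of the proof of the Theorem} Assertions $1^o$ and $2^o$ are Propositions 5.2 and 6.1. For $G=U(\ell^2)$, they show that the orbit relation of any Borel action of the unitary group is Borel reducible to isomorphism of II$_1$ factors. Together with the upper bound recalled in the Introduction, this gives $3^o$. The family $N_z\ot B(\ell^2)$ settles the II$_\infty$ case of $4^o$.

For the remaining cases we use two results on free products, taken with respect to faithful normal states, of factors with separable preduals.

(a) (Ueda \cite{U}) A free product of two diffuse factors is a full factor of type II$_1$ or III$_\lambda$ with $\lambda\ne0$. Its $T$-invariant is the set of $t$ at which both modular groups are trivial.

(b) (Houdayer and Ueda \cite{HU}) Let $M_1,M_2,M_1',M_2'$ be nonamenable factors, each of which is non-prime or has property Gamma. If $M_1*M_2\cong M_1'*M_2'$, then, up to a permutation of the indices, $M_i$ is stably isomorphic to $M_i'$.

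Let $P_0$ be the injective factor of the required type. Equip it with its trace in the II$_1$ case, with the Powers state if $0<\lambda<1$, and with any faithful normal state if $\lambda=1$. Put $P=L(\mathbb F_2)\ot P_0$, with the product state. The algebras $(N_z,\tau)*P$ form a Borel family, for the same reason as in 5.1. By (a), they are full factors of the same type as $P_0$. By $1^o$, their isomorphism class depends only on $Gz$.

Conversely, $N_z$ is nonamenable because it contains $M$. It has property Gamma because the functions $(-1)^{x_n}$ form a central sequence of unitaries of trace zero. Suppose that $N_z*P\cong N_{z'}*P$. By (b), $N_z$ and $N_{z'}$ are stably isomorphic to each other, or both are stably isomorphic to $P$. In either case $2^o$ gives $Gz=Gz'$. \QED

\head{6.3 Remark} We do not decide whether every orbit relation of a Polish group is Borel reducible to one of $U(\ell^2)$. By \cite{Sa} and the Theorem, this is the case exactly when isomorphism of separable C*-algebras is Borel reducible to isomorphism of II$_1$ factors.

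\end{document}
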